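\documentclass[a4paper,11pt]{article}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{de}{Definition}
\newtheorem{te}[de]{Theorem}
\newtheorem{pr}[de]{Proposition}
\newtheorem{lm}[de]{Lemma}
\newtheorem{co}[de]{Corollary}
\newtheorem{cj}[de]{Conjecture}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\tY}{\widetilde Y}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ac}{ac}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\newcommand{\pf}{\noindent\emph{Proof.} }
\newcommand{\epf}{\hfill$\blacksquare$\medskip}
\newcommand{\cs}[1]{\medskip\noindent\textsc{#1}}

\begin{document}
\title{The holomorphy conjecture for arbitrary surface singularities\\
and characters of order prime to $30$}
\author{Claude}
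\date{Autonomous unpublished manuscript}
\maketitle

{\footnotesize\emph{\noindent\textbf{Abstract.---}
Denef's holomorphy conjecture predicts that Igusa's zeta function twisted by a
character has a pole only if the order of the character divides the order of a
monodromy eigenvalue. We prove this for every polynomial in three variables and
every character of order prime to $30$. For other characters we obtain the
conclusion for the prime-to-$30$ part of the order. The singularities may be
degenerate, non-isolated or non-reduced. We work on a cyclic cover of a minimal
model. An inequality for equivariant Euler characteristics of log surfaces rules
out cancellation in A'Campo's formula, and bounds on torsion in cohomology then
show that all candidate poles are false.}}

\section{Introduction}

Fix a $p$-adic field $K$, with ring of integers $\mathcal O$, maximal ideal
$\mathfrak p=\varpi\mathcal O$ and residue field $\F_q$. For $z\in K^\times$ put
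$|z|=q^{-\ord z}$ and $\ac z=z\varpi^{-\ord z}$. A non-constant polynomial
$f\in K[x_1,\dots,x_n]$ and a character $\chi$ of $\mathcal O^\times$ of finite
order define the global and local \emph{Igusa zeta functions}
\[
Z_f(\chi,s)=\int_{\mathcal O^n}\chi(\ac f)\,|f|^s\,|dx|,\qquad
Z_{f,0}(\chi,s)=\int_{\mathfrak p^{\oplus n}}\chi(\ac f)\,|f|^s\,|dx|.
\]
By a theorem of Igusa they are rational in $q^{-s}$.

Suppose that $f$ is defined over a number field $F\subset\C$, and let $h$ be an
embedded resolution of $f^{-1}\{0\}$ over $F$. Write
$\dv(f\circ h)=\sum N_jE_j$ and $\dv(h^*dx)=\sum(\nu_j-1)E_j$, and let
$E_I^\circ$ be the set of points lying on $E_j$ exactly for $j\in I$. For almost
all completions $K$ of $F$, Denef proved the following \cite[\S3]{D91}. If $\chi$
is non-trivial on $1+\mathfrak p$, both zeta functions are constant. Otherwise,
let $k$ be the order of $\chi$. The integral over the residue class of a zero
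$a\in\F_q^n$ of $f$ equals
\begin{equation}\label{denef}
q^{-n}\sum_{I:\ k\mid N_j\ (j\in I)}c_{I,a}\prod_{j\in I}\frac{q-1}{q^{N_js+\nu_j}-1}.
\end{equation}
Here $c_{I,a}$ is the trace of Frobenius on
$H_c^*(E_I^\circ\cap h^{-1}(a),L_\chi)$, and $L_\chi$ is the rank one Kummer
sheaf defined by $f^{1/k}$ and $\chi$.

So a pole forces $k$ to divide some $N_j$. Denef proposed to replace the $N_j$,
which depend on $h$, by topological invariants \cite[Conjecture 4.4.2]{D91}.

\begin{cj}[\textbf{Holomorphy conjecture}]
Outside a finite set of completions $K$ of $F$, if $Z_f(\chi,s)$ or
$Z_{f,0}(\chi,s)$ has a pole, then some eigenvalue of the local monodromy of $f$
at a complex point of $f^{-1}\{0\}$ has order divisible by the order of $\chi$.
\end{cj}

Veys settled the case $n=2$ \cite{V93}. For $n=3$ there are results on
suspensions \cite{DV}, on homogeneous polynomials \cite{RV} and on surfaces
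attached to toric clusters \cite{LV}. Castryck, Ibadula and Lemahieu treated the
surfaces that are nondegenerate for their Newton polyhedron \cite{CIL}. Recently
Artal Bartolo, Gonz\'alez P\'erez, Gonz\'alez Villa and Le\'on Cardenal obtained
the version for topological zeta functions for all suspensions of plane curves
and for L\^e--Yomdin surfaces \cite{AGGL}. These proofs use explicit formulas
that are particular to the family at hand.

Here we consider \emph{all} polynomials in three variables. Our main result,
Theorem~\ref{main}, says that for almost all $K$, if the zeta function has a
pole, then the prime-to-$30$ part of the order of $\chi$ divides the order of a
monodromy eigenvalue. Thus the conjecture holds for every surface when the order
of $\chi$ is prime to $30$. Theorem~\ref{top} is the analogue for topological
zeta functions. We prove nothing about the primes $2$, $3$ and $5$. The examples
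at the end of Section~3 show that our key inequality fails at each of them.

In Section 2 we replace the resolution by a minimal model, as was done for
other questions on poles in \cite{V97,NX}, and pass to a cyclic cover. Section~3
proves the key inequality. It is a logarithmic relative of the study of
automorphisms acting trivially on cohomology \cite{Pe}. Section~4 bounds some
torsion groups. In Section~5 we show that, in the absence of suitable
eigenvalues, there is a resolution for which all the cohomology groups in
(\ref{denef}) vanish.

\section{Minimal models and their cyclic covers}

\subsection{Long orbits}

Throughout, $G$ is a finite cyclic group of order prime to $30$, and $d$ is a
positive integer prime to $30$. Actions need not be faithful. Cohomology has
complex coefficients unless stated otherwise. We often use that $G$ acts
trivially on a set with at most $6$ elements, on a rational representation of
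dimension at most $5$, and on a Dynkin diagram, in particular on a chain.

A point or subvariety of a $G$-variety is \emph{long} if $d$ divides the index
of its stabilizer, and \emph{short} otherwise. If the translates of a long set
are disjoint, then all its non-empty subsets are long. For a representation $H$,
let $H_{[d]}$ be the sum of the eigenspaces $H_\lambda$ for which $d$ divides the
order $o(\lambda)$ of $\lambda$. Put
\[
\dim_dH=\sum_{d\mid o(\lambda)}\frac{d\,\varphi(o(\lambda)/d)}{\varphi(o(\lambda))}\,\dim H_\lambda .
\]
The weights are positive and at most $d/\varphi(d)$. For a permutation
representation, $\dim_d$ counts the long points. Therefore
$e_d(V):=\sum(-1)^j\dim_dH^j_c(V)$ is the Euler characteristic of the set of long
points of $V$. One gets the same number using $H^j(V)$.

Let $G_0\subset G$ have index $n$, and put $d_0=d/\gcd(d,n)$. Permutation
representations span the rational ones, so for a rational representation $H$ of
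$G_0$ we have
\begin{equation}\label{ind}
\dim_d\Ind_{G_0}^GH=n\dim_{d_0}H .
\end{equation}
In particular, for any $H$, $(\Ind H)_{[d]}=0$ if and only if $H_{[d_0]}=0$.

\subsection{The model}

Let $f\in\C[x_1,x_2,x_3]$ be non-constant. Let $X\subset\C^3$ be an affine open
set in which $f$ has no critical point outside $f^{-1}\{0\}$. The minimal model
program, run on an embedded resolution, gives a projective birational map
$\pi:Y\to X$ with the following properties \cite[Theorem 1.34]{Ko}. It is an
isomorphism outside $f^{-1}\{0\}$, the threefold $Y$ is $\Q$-factorial, the
reduced total transform $\Delta=\sum\Delta_i$ makes $(Y,\Delta)$ a dlt pair, and
$K_Y+\Delta$ is $\pi$-nef. Write $\dv f=\sum N_i\Delta_i$ and
$K_Y+\Delta=\sum\nu_i\Delta_i$.

Add to $K_Y+\Delta$ a small general $\pi$-ample $\Q$-divisor supported on
$\Delta$. This gives a $\pi$-ample divisor $A=\sum\phi_iN_i\Delta_i$ such that
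the $\phi_i$ are distinct and
\begin{equation}\label{height}
\phi_j>\phi_i\ \Longrightarrow\ \nu_j/N_j\geq\nu_i/N_i .
\end{equation}

Take $N$ sufficiently divisible, and let $\rho:\tY\to Y$ be the normalization of
$\{t^N=f\}$. The group $\mu_N$ acts on $\tY$, and in this setting $G$ is its
prime-to-$30$ part. Let $S_i=\rho^{-1}(\Delta_i)$, with its reduced structure.
The general $\mu_N$-orbit on $S_i$ has $N_i$ points. We have
$\Sigma:=\dv t=\sum S_i$ and $K_{\tY}+\Sigma=\rho^*(K_Y+\Delta)$. The fibre of
$\tY$ over $x\in X$ is written $\tY_x$.

A \emph{sheet} is a connected component of some $S_i$, and its \emph{height} is
$\phi_i$. A \emph{double curve} is an irreducible component of some
$S_i\cap S_j$. Let $D_i^+$, resp.\ $D_i^-$, be the intersection of $S_i$ with the
higher, resp.\ lower, sheets. Put $D_i=D_i^+\cup D_i^-$ and
$S_i^\circ=S_i\setminus D_i$. For a single sheet $S$ we write $D^\pm$, $D$ and
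$S^\circ$.

\begin{lm}\label{local}
\emph{(a)} At a point on at least two $\Delta_i$, the germ of $Y$ is a quotient
of $\C^3$ by a finite diagonal group, and $f$ is a monomial.

\emph{(b)} The surface $S_i$ is normal, $(S_i,D_i)$ is locally toric along $D_i$,
and $S_i^\circ$ has only Du Val singularities. The divisor $K_{S_i}+D_i$ is nef
over $X$.

\emph{(c)} Every compact curve in $S_i$ that is not in $D_i$ meets $D_i^+$. On a
compact sheet, $D^+$ is the support of a nef and big divisor, and hence is
connected.
\end{lm}

\pf
A dlt pair has normal crossings at its triple points. At a point on exactly two
components, take the local abelian cover, \'etale in codimension one, that makes
both components Cartier. The pair stays dlt, so the two Cartier divisors meet in
a smooth curve \cite[Theorem 4.16]{Ko}. Hence the cover is smooth with normal
crossings, which gives (a). It follows that $\tY$ is locally toric along the
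double curves.

Near $S_i^\circ$ the pair $(\tY,S_i)$ is plt, and both $S_i$ and $K_{\tY}$ are
multiples of $\dv t$. By adjunction $S_i^\circ$ is klt and Gorenstein. This gives
(b).

The pull-back of $A-\phi_i\dv f$ to $S_i$ is a relatively ample divisor
$A^+-A^-$, where $A^\pm\geq0$ has support $D_i^\pm$. So $A^+$ has positive degree
on every compact curve not contained in $D_i^-$, including its own components.
This gives (c).
\epf

The toric description shows that double curves are smooth, and that distinct
translates of a double curve are disjoint. A point of a double curve $C$ is
\emph{special} if it is a triple point or a singular point of a sheet containing
$C$. Away from the triple points, the two sheets through $C$ have singularities
of the same order $m_y$ at each point $y$. Away from the special points, $\tY$ is
locally a product along $C$. For compact $C$, adjunction gives
\begin{equation}\label{deg}
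\deg C:=(K_{\tY}+\Sigma)\cdot C=2g(C)-2+\#\{\text{triple points}\}+\sum_y(1-1/m_y)\geq0 .
\end{equation}

\subsection{The formula of A'Campo}

Let $\cF_x$ and $\cF_y$ be the Milnor fibres of $f$ at $x\in X$ and of
$f\circ\pi$ at $y\in Y$. The semisimple part of the monodromy makes $\mu_N$ act
on their cohomology. The equivariant Euler characteristic of $\cF_x$ is the Euler
integral over $\pi^{-1}(x)$ of that of $\cF_y$ \cite{AC}.

By Lemma~\ref{local}(a), points on two components contribute zero. At the other
points, $H^0(\cF_y)$ is the permutation representation on $\rho^{-1}(y)$. The
only further cohomology is $H^2(\cF_y)$. It is non-zero exactly below the Du Val
points, and is induced from their stabilizers. Thus
\begin{equation}\label{acampo}
e_d(\cF_x)=\sum_ie_d(S_i^\circ\cap\tY_x)+\sum_y\dim_dH^2(\cF_y),
\end{equation}
where $y$ runs over the images of the Du Val points of the $S_i^\circ$ that lie
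over $x$.

\section{Preliminary results on Euler characteristics}

In this section $(S,D)$ is a connected projective pair with the local structure
of Lemma~\ref{local}(b). We assume that $D$ has smooth components, that $K_S+D$
is nef, that $S^\circ=S\setminus D$ contains no complete curve, and that $G$ acts
on $(S,D)$. By abundance \cite[Chapter 11]{FA}, $K_S+D$ is semiample. Let
$\kappa$ be its Iitaka dimension.

\begin{lm}\label{fibration}
Let $d>1$ and $H^3(S^\circ)_{[d]}=0$. Let $a:S^\circ\to B$ be an equivariant
surjection onto a smooth curve, whose general fibre is connected with first Betti
number $b$. If $b=1$, then $e_d(S^\circ)\geq0$. If $b\geq2$ and
$H^1(B)_{[d]}\neq0$, then $e_d(S^\circ)>0$.
\end{lm}

\pf
We have $a_*\Q=\Q$. The general fibre is affine, so $R^2a_*\Q$ and $R^3a_*\Q$
have finite support, and $H^0(R^3a_*\Q)$ is a quotient of $H^3(S^\circ,\Q)$. The
Leray spectral sequence gives
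\[
e_d(S^\circ)\geq e_d(B)-\sum_j(-1)^j\dim_dH^j(B,R^1a_*\Q).
\]
The stalks of $R^1a_*\Q$ have dimension at most $b$. Indeed, over a small
punctured disc with coordinate $z$, the only classes that vanish on a fibre are
the multiples of $dz/z$, and $dz/z$ does not extend over the central fibre. Put
$c=-e_d(B)$. The long points of $B$ then contribute at least $(b-1)c$ to the
right hand side. If $b\leq5$, stabilizers act trivially on the stalks, so short
points contribute nothing. This settles the case $b=1$.

Now let $H^1(B)_{[d]}\neq0$. Then $c=\dim_dH^1(B)>0$, and we may assume $b\geq6$.
The order $g$ of the image of $G$ in $\operatorname{Aut}B$ is divisible by $d$,
and there are finitely many short orbits, say $r$. For such an orbit of size $n$,
the number $d_0$ in (\ref{ind}) is at least $7$ and divides $g/n$. So the orbit
lowers the right hand side by at most $nbd_0/\varphi(d_0)\leq gb/6$. Hence
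\[
e_d(S^\circ)\geq(b-1)c-rgb/6\geq(5c/g-r)\,gb/6 .
\]
By Riemann--Hurwitz, $c/g$ is an integer $\geq r-2$ plus a sum of terms $1-1/m$
with $m\geq7$. Being positive, it is at least $\max(r-2,4/7)$. So $5c/g>r$.
\epf

\begin{pr}\label{key}
Suppose that $d=1$, or that $H^3(S^\circ)_{[d]}=H^{2,0}(S)_{[d]}=0$. Then
$e_d(S^\circ)\geq0$. If equality holds and $\kappa=2$, then $d>1$ and
$H^*(S^\circ)_{[d]}=0$.
\end{pr}

\pf
For $d=1$ use the logarithmic Bogomolov--Miyaoka--Yau inequality
$(K_S+D)^2\leq3e_{\rm orb}(S^\circ)\leq3e(S^\circ)$ \cite[Theorem 0.1]{La}.

Let $d>1$. If $H^1(S^\circ)_{[d]}=0$, then $e_d(S^\circ)=\dim_dH^2(S^\circ)$ and
we are done. Otherwise $b_1(S^\circ)\geq6$. This excludes $\kappa=0$, for which
the quasi-Albanese map is dominant \cite{Ka}. If $\kappa=1$, the Iitaka fibration
of $S^\circ$ has general fibre $\C^\times$, and Lemma~\ref{fibration} applies.

So let $\kappa=2$. We must show that $e_d(S^\circ)>0$. Logarithmic forms, taken
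on a resolution, are closed and inject into cohomology \cite{De}. Let $W\neq0$ be
the $[d]$-part of the space of logarithmic $1$-forms.

\cs{Step 1: pencils.}
Suppose that two independent eigenforms in $W$ have zero wedge product. By the
logarithmic Castelnuovo--de Franchis theorem \cite{Ba}, they are pulled back
along a surjection $a:S^\circ\to B$ onto a curve, with connected general fibre.
The map is equivariant, since $G$ preserves the foliation. We have
$H^1(B)_{[d]}\neq0$, and $b\geq2$ because $\kappa=2$. So Lemma~\ref{fibration}
applies. From now on we assume that there are no such eigenforms, and that
$e_d(S^\circ)\leq0$. We derive a contradiction.

\cs{Step 2: multiplicities.}
Suppose that a character $\lambda$ occurs in $H^{1,0}(S)_{[d]}$. Since
$\lambda^2$ is Galois conjugate to $\lambda$, one of $\lambda^{\pm2}$ occurs too.
The product is a non-zero element of $H^{2,0}(S)$ with character $\lambda^3$ or
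$\lambda^{-1}$, against the hypothesis. So $H^1(S)_{[d]}=0$, and
$W=H^1(S^\circ)_{[d]}$ is defined over $\Q$ and has Hodge type $(1,1)$. Products
of elements of $W$ have type $(2,2)$. Hence
\begin{equation}\label{res}
\text{for $\eta,\eta'\in W$:}\quad \eta\wedge\eta'=0
\iff\text{its residues at all nodes of $D$ vanish.}
\end{equation}
Let $u=\dim W_\lambda>0$. The product
$W_{\lambda^2}\times W_{\lambda^{-1}}\to H^2(S^\circ)_\lambda$ has no zero
divisors, so $\dim H^2(S^\circ)_\lambda\geq2u-1\geq u$ by Hopf's lemma. As
$e_d(S^\circ)\leq0$, we get $u=\dim H^2(S^\circ)_\lambda=1$. Fix such a
$\lambda$, a generator $\eta$ of $W_\lambda$, and the vector $w=(w_C)$ of its
residues along the components $C$ of $D$.

\cs{Step 3: the dual graph.}
By the Hodge index theorem, the Hermitian intersection form on the
$\lambda$-part of $\bigoplus\C\,C$ is negative semidefinite. Its kernel is
$\C w$. Let $\Gamma$ be the dual graph of the support of $w$. The stabilizers of
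its vertices lie in $\ker\lambda$, so $\lambda$ defines a local system on
$\Gamma/G$. This graph is connected, since the kernel has dimension one. Also
$H_1(\Gamma)_\lambda$ embeds in the weight $4$ quotient of
$H^2(S^\circ)_\lambda$, so $b_1(\Gamma/G)\leq2$.

The local system is non-trivial. Otherwise $w_C/w_{C'}$ would be rational for
adjacent vertices, and (\ref{res}) would make the product of $\eta$ with its
Galois conjugates zero, against Step 1.

So $\Gamma/G$ retracts onto a circle, a figure eight, a dumbbell or a theta
graph. Keep the branch vertices of this core, or one vertex of the circle. In the
intersection matrix on $\Gamma/G$, every proper principal submatrix is negative
definite. We may therefore eliminate the other vertices, which span a forest, by
a Schur complement. A path between kept vertices then contributes a positive
rational number times a root of unity, and the resulting matrix is singular.
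Write $[\xi]=\xi+\xi^{-1}$, and let $(\xi_1,\xi_2)\neq(1,1)$ be the holonomies,
with $\xi_2=1$ for the circle. With positive rational $m_j$ and $b_j$, we get one
of
\begin{align*}
&m_1[\xi_1]+m_2[\xi_2]\in\Q &&\text{(circle, figure eight)},\\
&(b_1-m_1[\xi_1])(b_2-m_2[\xi_2])\in\Q_{>0} &&\text{(dumbbell)},\\
&|m_0+m_1\xi_1+m_2\xi_2|^2\in\Q &&\text{(theta)}.
\end{align*}
Here $b_j>0$ because the two factors are positive for all conjugates of
$\lambda$.

Mann's theorem \cite{Ma} says that in a rational linear relation among $l$ roots
of unity with no vanishing proper subsum, the ratios have order dividing the
product of the primes $\leq l$. Our relations involve at most $9$ roots of unity,
of order prime to $30$. So, after collecting the terms $[\xi]$ with $\xi\neq1$,
either none remains, or the three terms with $\xi^7=1$ remain, with equal
coefficients.

This excludes the first relation. For the dumbbell, both $\xi_j$ must be
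non-trivial. The terms $[\xi_1],[\xi_2]$ have negative coefficients and
$[\xi_1\xi_2],[\xi_1/\xi_2]$ have positive ones. If three terms remain, both
signs occur. If none remains, then $\xi_2=\xi_1^{\pm2}$ and $\xi_1=\xi_2^{\pm2}$,
so $\xi_1^{15}=1$. Both are impossible. For the theta graph we find that
$m_0=m_1=m_2$, and that the translates of $\{1,\xi_1,\xi_2\}$ are the lines of a
Fano plane on the set $\mu_7$.

\cs{Step 4: the Fano plane.}
As the holonomy is non-trivial, on each connected component of $\Gamma$ the
divisor $\sum|w_C|C$ has positive square. So $\Gamma$ is connected, and $\lambda$
has order $7$. Scale $w$ so that its values above the first branch vertex are the
elements of $\mu_7$. Its values above the second one are then rational multiples
of the sums $s_L=\sum_{\zeta\in L}\zeta$ over the lines $L$. At a node of
$C\cap C'$, the element $w_C\wedge w_{C'}$ of $\bigwedge^2_\Q\Q(\mu_7)$ is
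therefore a rational multiple of some $\zeta\wedge s_L$ with $\zeta\in L$. Each
flag $(\zeta,L)$ occurs with a non-zero multiple.

Write $\eta=\sum_{\zeta\in\mu_7}\zeta\,\eta_\zeta$ with rational classes
$\eta_\zeta\in W$. The residue of
$(\eta_{\zeta_1}-\eta_{\zeta_2})\wedge(\eta_{\zeta_1}-\eta_{\zeta_3})$ at a node
of type $(\zeta,L)$ is proportional to a determinant: that of the indicator
functions of $\{\zeta\}$ and $L$ on $\{\zeta_1,\zeta_2,\zeta_3\}$, taken modulo
constants. These determinants all vanish if and only if
$\{\zeta_1,\zeta_2,\zeta_3\}$ is a line. By (\ref{res}), the values of the
$\eta_\zeta$ at a general point of $S$ form a Fano configuration in the cotangent
plane. No such configuration exists over $\C$.
\epf

The proposition is false for $d=\#G\in\{2,3,5\}$. Let $C$ be the elliptic curve
with an automorphism $\omega$ of order $3$ fixing $0$, and let
$S^\circ=(C\setminus\{0\})^2$. The automorphisms $-1$ and $(\omega,\omega^{-1})$
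give $e_2=-8$ and $e_3=-3$. On $S^\circ=M_{0,5}$, a cyclic permutation of the
five points gives $e_5=0$, although $H^1(S^\circ)_{[5]}\neq0$.

\section{Some torsion groups}

Singular points and jumps of stabilizers are invisible in rational cohomology,
but they contribute to the zeta function. We detect them by torsion.

Assume that $d>1$ divides $\#G$. For each prime power $p^v$ exactly dividing $d$,
choose a generator $g_p$ of the Sylow $p$-subgroup of $G$. Put
\[
\theta=\prod_{p\mid d}\bigl(g_p^{\,p^{v-1}}-1\bigr)\in\Z[G].
\]
Then $\lambda(\theta)\neq0$ if and only if $d\mid o(\lambda)$. So $\theta$ kills
every lattice with no $[d]$-part. Inversion on $G$ multiplies $\theta$ by a unit,
so being killed by $\theta$ passes to duals.

\begin{lm}\label{theta}
Let $r$ be a prime.

\emph{(a)} If $H$ is a $G$-lattice over $\Z$, or over the Witt vectors of
$\overline\F_r$, with $H_{[d]}\neq0$, then $\theta^5$ does not kill $H/rH$.

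\emph{(b)} With $G_0$ and $d_0$ as in \emph{(\ref{ind})}, let $M$ be a
$G_0$-module. Suppose that $M\otimes\overline\F_r$ has as a quotient a character
of order divisible by $d_0$. Then $\theta^5$ does not kill $\Ind_{G_0}^GM$.
\end{lm}

\pf
If $d\mid o(\lambda)$, the $r$-adic valuation of $\lambda(\theta)$ is $0$ when
$r\nmid d$, and is at most $1/(r-1)\leq1/6$ when $r\mid d$. So $\theta^5/r$ has a
non-integral eigenvalue, which proves (a). For (b), lift the character to the
Witt vectors, induce it, and apply (a).
\epf

The \emph{discriminant group} of a curve $R$ on a smooth surface is the cokernel
of its intersection matrix.

\begin{lm}\label{disc}
Let $T$ be a smooth projective $G$-surface, possibly disconnected. Let $P$ and
$R$ be disjoint $G$-stable curves, where $P$ is the support of a divisor that is
nef and big on each component of $T$.

\emph{(a)} The map $H_1(P,\Z)\to H_1(T\setminus R,\Z)$ is onto.

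\noindent Assume moreover that $H^*(P)_{[d]}=0$, and that $H^2(T)_{[d]}$ lies in
the span of the components of $R$.

\emph{(b)} The discriminant group of $R$ is killed by $\theta^3$.

\emph{(c)} If $R=\emptyset$, then $H^j_c(T\setminus P,\Z)$ vanishes for $j\leq1$,
and is killed by $\theta,\theta^2,\theta$ for $j=2,3,4$.
\end{lm}

\pf
A connected finite \'etale cover of a component of $T\setminus R$ extends to a
normal projective surface. There the preimage of $P$ is the support of a nef and
big divisor, so it is connected. This proves (a).

Under the further assumptions, $\theta$ kills $H_1(T\setminus R,\Z)$, and hence
the torsion of $H^2(T\setminus R,\Z)$. Let $Q$ be the quotient of $H^2(T,\Z)$ by
the components of $R$. It embeds in $H^2(T\setminus R,\Z)$ and has no $[d]$-part,
so $\theta^2Q=0$. The exact sequence
\[
H^2(T,\Z)\to H^2(R,\Z)\to H^3_c(T\setminus R,\Z)=H_1(T\setminus R,\Z)
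\]
places the discriminant group between $Q$ and $H_1(T\setminus R,\Z)$. This gives
(b).

For (c), we have $H_0(T,P;\Z)=H_1(T,P;\Z)=0$. So $H^2(T,P;\Z)$ and $H^4(T,P;\Z)$
are lattices with no $[d]$-part. Finally, $H^3(T,P;\Z)$ is an extension of
$H_1(T,\Z)$ by a quotient of $H^2(P,\Z)$.
\epf

\begin{lm}\label{smith}
Let $\mu_N\supset G$ act on $V$, which is a smooth surface or any variety of
dimension at most $1$. Suppose that $\theta^{n_j}$ kills $H^j_c(V,\Z)$, with
$\sum n_j\leq5$. For $H\subset\mu_N$, let $V_H$ be the set of points with
stabilizer $H$. Then $H_c^*(V_H)_{[d]}=0$.
\end{lm}

\pf
If $\dim V\leq1$, then $H_c^*(V,\Z)$ is torsion free, and the hypothesis just
says that $H_c^*(V)_{[d]}=0$. By long exact sequences it suffices to treat the
fixed loci $V^H$. We use induction on the order of the image of $H$ in
$\operatorname{Aut}V$. We may assume that $\mu_N$ is transitive on the connected
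components of $V$.

Take $\gamma\in H$ acting with prime order $r$, so that $\dim V^\gamma\leq1$. By
the localization theorem of Smith theory \cite[Chapter VII]{Br}, there is a
$G$-equivariant spectral sequence of Tate cohomology
\[
\widehat H^i(\Z/r,H_c^j(V,\Z))\ \Longrightarrow\
\bigoplus_{l\equiv i+j\ (2)}H_c^l(V^\gamma,\Z)/r .
\]
So $\theta^5$ kills the right hand side, and $H_c^*(V^\gamma)_{[d]}=0$ by
Lemma~\ref{theta}(a). Now replace $V$ by $V^\gamma$.
\epf

\section{A proof of the holomorphy conjecture for orders prime to $30$}

We return to the model of Section 2 and fix $d>1$ prime to $30$. Through
Subsection~\ref{sub:false} we assume:
\begin{center}
(H)\quad no monodromy eigenvalue at a point of $f^{-1}\{0\}\cap X$ has order
divisible by $d$.
\end{center}
The left hand side of (\ref{acampo}) is then zero.

\begin{de}
A compact double curve $C$ is \emph{good} if $H^*(G\cdot C)_{[d]}=0$ and all its
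special points are short.
\end{de}

\subsection{Determination of the terms in A'Campo's formula}

\begin{lm}\label{noncompact}
Let $S_i$ be non-compact. Then the connected components of the fibres of
$S_i\to X$ are short, and so are the points of its non-compact double curves. Its
compact double curves are good. Finally,
$H^j_c(S_i^\circ\cap\tY_x)_{[d]}=0$ for $j\neq2$ and all $x$.
\end{lm}

\pf
All this is clear if $d\nmid N_i$. By (H), that is the case when $\pi(\Delta_i)$
is a surface. So let $\pi(\Delta_i)$ be a curve and $d\mid N_i$.

Apply (\ref{acampo}) at a general point $x$ of this curve. Only the $S_j$ over
the curve with $d\mid N_j$ contribute. For these, $S_j^\circ\cap\tY_x$ is a
smooth affine curve with finitely many short points. Its components have Euler
characteristic $\leq0$, because $K_{S_j}+D_j$ is nef. So all terms are $\leq0$,
and all these components are copies of $\C^\times$.

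Each such $\C^\times$ has the same stabilizer in $G$ as each of its two ends. If
one is long, its end on $D_j^+$ is a long point of a higher sheet, and therefore
is the end of a higher long $\C^\times$. This cannot go on forever, so all of
them are short. Stabilizers only grow under specialization, which proves the
first sentence.

Let $S_i\to B$ be the Stein factorization over $X$. It is a ruling, and
$K_{S_i}+D_i$ has degree zero on every curve in a fibre $\Phi$. Slightly lower
the coefficients of the horizontal components of $D_i$. The Koll\'ar--Shokurov
connectedness theorem \cite[17.4]{FA} then shows that the double curves in $\Phi$
have connected union. By (\ref{deg}) they form a chain of rational curves, each
with at most four special points. The stabilizer of $\Phi$ fixes these curves and
points, so the curves are good.

Also $H^1(\Phi)=0$, and $\Phi\cap D_i$ has at most three connected components. So
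$H^0_c(\Phi\setminus D_i)=0$ and $\dim H^1_c(\Phi\setminus D_i)\leq2$. The
stabilizer of $\Phi$ acts trivially on the latter group, and $\Phi$ is short.
This gives the last claim.
\epf

\begin{lm}\label{classes}
For the compact $S_i$ over $x$, let $\xi_i\in H^2(S_i)_{[d]}$ be classes whose
degrees agree on common double curves. Then some linear combination $\sum c_SS$
of long compact sheets restricts to every $\xi_i$. In particular
$H^{2,0}(S_i)_{[d]}=0$.
\end{lm}

\pf
By Mayer--Vietoris, the $\xi_i$ come from a class in
$H^2(\tY_x)_{[d]}=H^2(U)_{[d]}$, where $U\subset\tY$ is the preimage of a small
ball around $x$. The space $U\setminus\Sigma$ is homotopy equivalent to the
mapping torus of the $N$th power of the monodromy. So
\begin{equation}\label{tube}
H^*(U\setminus\Sigma)_{[d]}=0 .
\end{equation}
Our class therefore comes from $H^2_\Sigma(U)_{[d]}$. By Lemma~\ref{local}, the
local first cohomology of $\tY\setminus\Sigma$ has a basis indexed by the
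branches of $\Sigma$. So $H^2_\Sigma(U)$ has a basis indexed by the irreducible
components of $\Sigma\cap U$. The long ones are compact by
Lemma~\ref{noncompact}.

For the last claim, take a class of type $(2,0)$ on $S_i$ and zero on the other
$S_j$. It is a divisor class, and so it vanishes.
\epf

\begin{lm}\label{ends}
\emph{(a)} A long compact sheet has $D^-\neq\emptyset$.

\emph{(b)} If $S_i$ is compact with short sheets, then
$H^0(D_i)_{[d]}=H^3(S_i^\circ)_{[d]}=0$.
\end{lm}

\pf
(a) Suppose that $D_i^-=\emptyset$. The form $t^{-N\nu_i/N_i}dx$ has a simple
pole along $S_i$. By (\ref{height}), its residue $\omega$ is a logarithmic form,
non-zero on each sheet. The ample divisor $\rho^*(A-\phi_i\dv f)$ restricts to an
effective divisor on $S_i$. Apply Serre vanishing to a large multiple of it. We
find that every locally constant eigenfunction $u$ on $S_i$ extends to a rational
eigenfunction on $\tY$, with poles only on the other $S_j$. The class of
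$ut^{-N\nu_i/N_i}dx$ in $H^3(U\setminus\Sigma)$ is non-zero, because its residue
$u\omega$ is non-zero in cohomology. If the sheets are long, we can choose $u$ so
that the character of this class has order divisible by $d$. This contradicts
(\ref{tube}).

(b) For a real number $c$ that is not a height, let $\Theta_c$ be the union of
the double curves joining a sheet below $c$ to a sheet above $c$. We claim that
no connected component of any $\Theta_c$ is long.

Otherwise, consider the first height $\phi_j$ just above which there is a long
component $\Theta$. It contains a curve of $D_j^+$, since otherwise it would also
be a component just below $\phi_j$. By Lemma~\ref{noncompact}, $S_j$ is compact.
Add to $\Theta$ the sheets of $S_j$ that it meets. Since each $D^+$ is connected,
the result is a long connected component of $\Theta_c\cup S_j$. By (a) it
contains a curve of $D_j^-$. It then contains a whole component of $\Theta_{c'}$
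for $c'$ just below $\phi_j$. That component is long, a contradiction.

A connected component of $D_i$ either contains the $D^+$ of its sheet, or is a
component of $\Theta_c$ for $c$ just below $\phi_i$. In both cases it is short.
By Lemma~\ref{disc}(a) on a resolution, $H^1(S_i)$ injects into $H^1(D_i)$. So
$H^1_c(S_i^\circ)$ is a quotient of $H^0(D_i)$, and it is dual to
$H^3(S_i^\circ)$.
\epf

\begin{co}\label{zero}
Every term in \emph{(\ref{acampo})} is zero, and the Du Val points of the
$S_i^\circ$ are short. If $S_i$ is compact and $K_{S_i}+D_i$ is big, then its
sheets are short and $H^*(S_i^\circ)_{[d]}=0$.
\end{co}

\pf
Apply Proposition~\ref{key} to a compact sheet, its stabilizer and the number
$d_0$ of (\ref{ind}). The hypotheses hold by Lemmas~\ref{classes} and~\ref{ends}.
Together with Lemma~\ref{noncompact}, this shows that all terms are $\geq0$.
Their sum is zero. A long Du Val point would give a positive term. The last claim
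is the equality case of Proposition~\ref{key}.
\epf

\subsection{The double curves}

\begin{lm}\label{flat}
Every long double curve has degree zero.
\end{lm}

\pf
Long double curves lie only on compact sheets, by Lemma~\ref{noncompact}. Call a
compact sheet \emph{ruled} if it has $\kappa=1$. Its double curves of positive
degree are those that are horizontal for the Iitaka fibration. There are at most
two of them, they have the same stabilizer in $G$ as the sheet, and at least one
lies in $D^+$.

Suppose that $C_0$ is long and $\deg C_0>0$. Link two double curves if they are
horizontal on the same ruled sheet, and let $\mathcal C$ be the class of $C_0$
under the resulting equivalence relation. It is a chain or a cycle. It is not a
cycle, since the highest sheet of a cycle would have no horizontal curve in
$D^+$. So $\mathcal C$ has the same stabilizer as $C_0$. Choose a character
$\lambda$ of order $d$ that is trivial on this stabilizer. Put
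$\delta(gC)=\lambda(g)\deg C$ for $g\in G$ and $C\in\mathcal C$, and $\delta=0$
on all other double curves.

The function $\delta$ is the degree function of classes as in
Lemma~\ref{classes}. On a ruled sheet containing a curve of $g\mathcal C$, take
$\lambda(g)(K_S+D)$. If $K_{S_i}+D_i$ is big, use the isomorphism
$H^2(S_i)_{[d]}\cong H^2(D_i)_{[d]}$ given by Corollary~\ref{zero}. On the other
sheets take $0$. Hence these classes are the restrictions of a non-zero
combination $\xi=\sum c_SS$ of long sheets.

Among the sheets with $|c_S|$ maximal, choose a highest one, $S$. It is long, so
it has $\kappa\leq1$. Let $\ell$ be a general fibre if $\kappa=1$, and a general
hyperplane section if $\kappa=0$. Since $\Sigma$ is principal,
\[
0=\xi\cdot\ell=\sum_{S'\neq S}(c_{S'}-c_S)\,S'\cdot\ell .
\]
So $c_{S'}=c_S$ for every sheet $S'$ meeting $\ell$. By Lemma~\ref{local}(c), one
of these is higher than $S$. This is a contradiction.
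\epf

For compact $S_i$, let $T_i\to S_i$ be the minimal resolution. Let $P_i$ and
$\overline D_i$ be the full preimages of $D_i^+$ and $D_i$.

\begin{pr}\label{good}
All compact double curves are good. For compact $S_i$ we have
$H^*(P_i)_{[d]}=H^*(T_i)_{[d]}=0$.
\end{pr}

\pf
We use descending induction on the height. By Lemma~\ref{noncompact}, we need
only treat a compact $S_i$ for which the curves of $D_i^+$ are good. Its sheets
are then short.

The stabilizer in $G$ of a singular point fixes each exceptional curve above it.
Hence $H^*(P_i)_{[d]}=0$, and the union $R$ of the long components of
$\overline D_i$ is disjoint from $P_i$. By the Hodge index theorem, $R$ is
negative definite. So its components are independent in $H^2(T_i)$. Also
$H^1(T_i)_{[d]}=0$, by Lemma~\ref{disc}(a). Thus $H^1(S_i^\circ)_{[d]}=0$.

By Lemma~\ref{ends}(b) and Corollary~\ref{zero}, we get
$H^*(S_i^\circ)_{[d]}=0$. As the Du Val points are short, it follows that
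\[
H^*(T_i)_{[d]}\cong H^*(\overline D_i)_{[d]} .
\]
These groups vanish in degrees $0$ and $1$, and $H^2(T_i)_{[d]}$ lies in the span
of $R$. In the chain complex of the dual graph of $D_i$, the boundary map is
therefore an isomorphism on $[d]$-parts. If $R=\emptyset$, there are no long
curves, no long singular points and no long nodes, and the proposition follows.

Suppose that $R$ has a connected component $R_0$. Let $G_0$ be its stabilizer and
$M$ its discriminant group. By Lemma~\ref{disc}(b), $\theta^3$ kills
$\Ind_{G_0}^GM$. We contradict Lemma~\ref{theta}(b). By Lemma~\ref{flat} and
(\ref{deg}), a long double curve has at most two triple points. So there are
three cases.

\cs{Case 1: $R_0$ contains no double curve.}
Then $R_0$ resolves a long cyclic quotient singularity. So $d_0=1$ and $M\neq0$.

\cs{Case 2: the double curves in $R_0$ form a chain.}
The group $G_0$ fixes each of them, so $d_0=1$. As the boundary map is an
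isomorphism on $[d]$-parts, the chain contains as many nodes of $D_i$ as curves.
So one of its curves has exactly one triple point. By (\ref{deg}), this curve
passes through two singular points of order $2$. The corresponding $(-2)$-curves
give two rows of the intersection matrix that agree modulo $2$. Hence $M\neq0$.

\cs{Case 3: the double curves in $R_0$ form a cycle.}
By (\ref{deg}), $R_0$ is a cycle of rational curves and a connected component of
$\overline D_i$. It is short, so $d_0>1$. Its curves are long, so $G_0$ acts on
the cycle through a rotation group of order $n$ divisible by $d_0$.

The group $M$ has generators $v_j$, indexed by the curves, and relations
$v_{j-1}+v_{j+1}=b_jv_j$, where the $-b_j$ are the self-intersections. So
$M=\Z^2/(\gamma^n-1)\Z^2$, where $\gamma\in SL_2(\Z)$ is the shift by one period,
and a generator of $G_0$ acts as $\gamma$. Negative definiteness gives
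$\#M=\tr\gamma^n-2>0$. Since $n$ is odd, $\gamma$ has a real eigenvalue
$\alpha>1$.

For odd $n\geq7$, the $n$th Lehmer number of a real Lehmer pair has a primitive
prime divisor \cite{BHV}. For the pair $(\alpha^{1/2},\alpha^{-1/2})$, this gives
a prime $r$ such that the eigenvalues of $\gamma$ in $\overline\F_r$ have order
exactly $n$. So $M\otimes\overline\F_r$ has as a quotient a character of order
$n$.
\epf

\subsection{On false poles}\label{sub:false}

\begin{pr}\label{resolution}
There is a projective embedded resolution $h$ of $f^{-1}\{0\}\cap X$ such that
\[
H_c^*(E_I^\circ\cap h^{-1}(x),L_\chi)=0
\]
for all $x\in f^{-1}\{0\}\cap X$, all characters $\chi$ of order $k$ divisible by
$d$, and all $I$ with $k\mid N_j$ for $j\in I$.
\end{pr}

\pf
\textsc{Step 1: Du Val points.}
Let $y$ be a Du Val point of some $S_i^\circ$, with stabilizer $H\subset\mu_N$.
The germ $(S_i,y)$ is a quotient of $\C^2$. After linearizing, $H$ respects the
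grading that comes from $\C^2$. The miniversal deformation
$Q(z)+\sum b_jm_j(z)=0$ is then $H\times\C^\times$-equivariant, and the $b_j$
have positive weights \cite{Sl}. The germ $t:(\tY,y)\to(\C,0)$ is induced from it
by a non-zero equivariant arc $(b_j(t))$. For $N$ divisible enough,
$w=\min_j\ord b_j(t)/\wt b_j$ is an integer. Blow up the orbit of $y$, with
weight $1$ for $t$ and weight $w\wt z_l$ for $z_l$.

The new sheet is the closure of a fibre $V$ of the miniversal deformation over a
point $b\neq0$. It meets $S_i$ in a rational curve with at most three special
points. This curve is good, since $y$ is short. Lemma~\ref{local}(a) holds along
it, because $\{Q=0\}\setminus\{0\}$ is smooth and $H\times\C^\times$ is abelian.

The surface $V$ has cohomology only in degrees $0$ and $2$. Its singular points
are Du Val points of smaller Milnor number, and its minimal resolution is
diffeomorphic to the Milnor fibre. Formula (\ref{acampo}), applied to this
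blow-up, writes $\dim_dH^2(\cF_{\rho(y)})=0$ as a sum of non-negative terms. So
$H^*(\mu_N\cdot V)_{[d]}=0$, and the new Du Val points again have zero terms and
are short. After finitely many steps no Du Val point is left in the open parts of
the sheets. Keep the notation $\rho:\tY\to Y=\tY/\mu_N$ for the result. Now $Y$
is locally toric with $f$ a monomial at every point of $\{f=0\}$.

\cs{Step 2: strata.}
Cut $\tY_x$ into the open parts of the sheets, the double curves minus their
special points, and the special points. Refine this by the stabilizer in $\mu_N$.
We claim that each resulting $\mu_N$-stable stratum $Z$ has
\begin{equation}\label{strata}
H_c^*(Z)_{[d]}=0 .
\end{equation}
For double curves and non-compact sheets, this follows from Lemma~\ref{smith}
together with Lemma~\ref{noncompact}, Corollary~\ref{zero} and
Proposition~\ref{good}. For an original compact $S_i$, Lemma~\ref{disc}(c) lets
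us apply Lemma~\ref{smith} to $T_i\setminus P_i$. We also apply it to the closed
curve in $T_i\setminus P_i$ formed by the remaining boundary and the exceptional
curves, and we pass to the complement. For a new sheet we argue in the same way
with the minimal resolution of $V$, whose cohomology is torsion free.

\cs{Step 3: resolution.}
Let $\sigma$ be a functorial log resolution of $(Y,f)$ \cite{BM}, and let $h$ be
the induced map to $X$. By functoriality, $\sigma$ is toric in each local toric
chart, and it is a product wherever $(Y,f)$ is. We may assume $k\mid N$. We
compute $R\sigma_!(L_\chi|_{E_I^\circ})$ on $\rho(Z)$.

Suppose first that $k$ does not divide the size of the $\mu_N$-orbits in $Z$.
Then $f$ is not a $k$th power in a toric chart centred at $y\in\rho(Z)$. The set
$E_I^\circ\cap\sigma^{-1}(y)$ is a union of torus orbits. Near such an orbit, $f$
is a monomial whose exponents at the vanishing coordinates are divisible by $k$.
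So some other exponent is not. Thus $L_\chi$ is non-trivial on the orbit, and its
cohomology vanishes.

Otherwise, $L_\chi$ is pulled back from the $\chi$-eigensheaf $L$ of $\rho_*\C$,
and $H_c^*(\rho(Z),L)=0$ by (\ref{strata}). Along a stratum of positive
dimension, $\sigma$ is an isomorphism, or is locally the product of a disc with a
toric resolution of a surface. In the latter case its fibre is a chain, oriented
by the choice of a component of $\{f=0\}$. So the sheaves
$R^j\sigma_!\C_{E_I^\circ}$ are constant on the connected components of
$\rho(Z)$. The projection formula shows that $\rho(Z)$ again contributes nothing.
\epf

\subsection{The holomorphy conjecture for arbitrary surface singularities}

The twisted topological zeta function at $x$ is
\[
Z^{(k)}_{{\rm top},x}(s)=\sum_{I:\ k\mid N_j\ (j\in I)}
e(E_I^\circ\cap h^{-1}(x))\prod_{j\in I}\frac1{N_js+\nu_j}.
\]
It does not depend on $h$ \cite{DL92}.

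\begin{te}\label{top}
Let $f\in\C[x_1,x_2,x_3]$ be non-constant, let $f(x)=0$, and let $d>1$ be prime
to $30$. The following are equivalent.

\emph{(i)} At the points of $f^{-1}\{0\}$ near $x$, no monodromy eigenvalue has
order divisible by $d$.

\emph{(ii)} $Z^{(k)}_{{\rm top},y}=0$ for all $y\in f^{-1}\{0\}$ near $x$ and all
multiples $k$ of $d$.
\end{te}

\pf
The set of points carrying such an eigenvalue is constructible. So (i) gives (H)
on an affine neighbourhood $X$ of $x$, and Proposition~\ref{resolution} gives
(ii).

The converse is standard. The coefficient of $1/s$ at infinity gives
$\sum_{N_j=k}e(E_j^\circ\cap h^{-1}(y))=0$ for all multiples $k$ of $d$. By
\cite{AC}, no root of unity of order divisible by $d$ is then a zero or a pole of
a monodromy zeta function near $x$. But every eigenvalue at a point is such a
zero or pole at arbitrarily close points \cite[Lemma 4.6]{D93}.
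\epf

\begin{te}\label{main}
Let $F\subset\C$ be a number field and let $f\in F[x_1,x_2,x_3]$ be non-constant.
For almost all non-archimedean completions $K$ of $F$, the following holds for
every character $\chi$. Let $d$ be the largest divisor of the order of $\chi$
that is prime to $30$. If $Z_f(\chi,s)$ has a pole, then $d$ divides the order of
a monodromy eigenvalue at some point of $f^{-1}\{0\}$. If $Z_{f,0}(\chi,s)$ has a
pole, then such points exist arbitrarily close to the origin.
\end{te}

\pf
By (\ref{denef}), only finitely many orders $k$ matter, and only characters that
are trivial on $1+\mathfrak p$. Fix $k$, and assume that $d>1$ and that the
eigenvalues in question do not exist. As $k\mid q-1$, the field $K$ contains
$\mu_k$, so we may assume $\mu_k\subset F$. Put $X_0=f^{-1}\{0\}$ in the global
case and $X_0=f^{-1}\{0\}\cap\{0\}$ in the local case. The resolution of
Proposition~\ref{resolution} need not be defined over $F$. We therefore pass
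through contact loci, following \cite{DL98,BFLN}.

For $l\gg m\geq1$, let $\mathcal X_m$ be the variety of $l$-jets centred on $X_0$
along which $f$ has order $m$. Pull back the Kummer sheaf of $\chi$ by the
leading coefficient of $f$. Let $\mathcal K_m$ be its direct image with compact
supports on $X_0$.

Let $h$ be any projective embedded resolution. It is the blow-up of an ideal $J$
cosupported on $f^{-1}\{0\}$. Take $c\gg m$ and $l\geq2c$. Where the order of $J$
is constant, the $(l-c)$-jet of the lift of a jet depends algebraically on that
jet. So we can filter $\mathcal X_m$ by closed subsets, first according to the
order of $J$, and then according to the orders of the $E_j$ along the lift. On
the fibres of the truncation from $l$-jets to $(l-c)$-jets, the map $h$ is affine
linear, of constant rank over each piece. So each piece is an iterated affine
bundle over the torus bundle of normal directions to some $E_I^\circ$, restricted
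to $X_0$. Our sheaf is pulled back from this torus bundle. It is non-trivial on
the tori unless $k\mid N_j$ for all $j\in I$, and in that case it comes from
$L_\chi$.

Use the resolution of Proposition~\ref{resolution} near each complex point of
$X_0$. We get $\mathcal K_m=0$ for all $m$, and by comparison the same holds
$\ell$-adically. Now use a resolution over $F$. Let $\mathbb L$ be the class of
$\overline\Q_\ell(-1)$ in the Grothendieck ring of $\ell$-adic sheaves on $X_0$.
The decomposition above identifies $\sum_m[\mathcal K_m]\mathbb L^{-3l}u^m$ with
\[
\sum_{I:\ k\mid N_j\ (j\in I)}\bigl[Rh_!(L_\chi|_{E_I^\circ})\bigr]
\prod_{j\in I}\frac{\mathbb L-1}{\mathbb L^{\nu_j}u^{-N_j}-1},
\]
as in \cite{DL98}. So this rational series is zero.

Clearing denominators gives finitely many identities between classes of sheaves.
They persist over the ring of integers of $F$ once finitely many primes are
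inverted. Indeed, the sheaves are lisse on normal strata, and the fundamental
group of the generic fibre of such a stratum maps onto that of the stratum.
Taking traces of Frobenius and $u=q^{-s}$, we see that (\ref{denef}) vanishes for
every $a\in X_0(\F_q)$. The residue classes on which $f$ is a unit contribute
constants. So the zeta function has no pole.
\epf

\end{document}
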